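\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\renewenvironment{proof}{{\bf Proof:}}{\mbox{}\hfill $\Box$\par\medskip}

\title{Local cyclic homology of $\ell^1$-group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We calculate the local cyclic homology of the Banach algebra $\ell^1(G)$ for every discrete group $G$. It is the direct sum, over the conjugacy classes of torsion elements, of the homology groups of their centralizers.
\end{abstract}

\section{Introduction}

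The cyclic homology of the group ring of a discrete group $G$ was determined by Burghelea \cite{Bu}. It splits according to the conjugacy classes of $G$. An element $v$ of finite order contributes the homology of its centralizer $Z_v$. We collect these groups in the $\Z/2\Z$-graded space
$$
{\mathcal H}_*(G)\,=\,\bigoplus_{[v],\ \mathrm{ord}(v)<\infty}\ \ \bigoplus_{k\equiv *\ (2)}H_k(Z_v,\C).
\eqno(1.1)
$$
The elements of infinite order contribute further terms. These may survive in periodic cyclic homology, even for groups of type $F_\infty$ \cite{EM}.

For Banach algebras one uses Puschnigg's local cyclic homology \cite{Pu2}, a variant of Connes' entire theory \cite{Co}. It receives a Chern character from topological $K$-theory and has similar continuity properties. The basic problem for group algebras is to decide whether
$$
HC^{\loc}_*(\ell^1(G))\,\simeq\,{\mathcal H}_*(G).
\eqno(1.2)
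$$
This is the counterpart in cyclic theory of the Bost conjecture on $K_*(\ell^1(G))$, see \cite{LR}. It is not a formal consequence of that conjecture, because cyclic classes are not known to be spanned by Chern characters. Puschnigg proved (1.2) for word-hyperbolic groups \cite{Pu3}, after a partial calculation had led him to the Kadison-Kaplansky conjecture for these groups \cite{Pu1}. He later treated non-positively curved groups \cite{Pu5}. In this approach the geometry of the group serves to compare the bar complex with a finite complex.

We prove (1.2) for all discrete groups. If $G$ is finitely generated, we obtain the same answer for every exponentially weighted algebra $\ell^1_\lambda(G)$, $\lambda\geq1$.

Our starting point is the idea of Puschnigg's paper \cite{Pu4} on algebraic crossed products. He attaches to a set $X$ a nilpotent extension $\C\langle X\rangle$ of the ground field, whose sections form an affine space. The cyclic complex of $\C G$ becomes a complex of coinvariants of twisted cyclic complexes of the free $G$-algebra $\C\langle G\rangle$. For a twist of finite order an affine homotopy then contracts $\C\langle G\rangle$ to $\C$. This homotopy joins distant points of $G$, and we have no control of it in the relevant norms. It does apply to $\C\langle X\rangle$ for finite sets $X\subset G$. The task is therefore to show that the completed complex ${\mathcal E}$ has the same homology as the union of its subcomplexes ${\mathcal E}_R$ of chains of diameter at most $R$:
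$$
\varinjlim_R H_*({\mathcal E}_R)\,\overset{\simeq}{\longrightarrow}\,H_*({\mathcal E}).
\eqno(1.3)
$$

To this end we view chains as families of paths in the affine space of sections of $\C\langle G\rangle$, where they can be averaged in time. The periodicity operator is multiplication by the curvature of a connection for the time shift. On paths which do not spend most of their time in a bounded set we construct a connection whose curvature $F$ has very small powers (Proposition 3.4). The geometric series for $(1+F)^{-1}$ then obeys the required bounds, and these paths can be discarded. The only geometric property of a finitely generated group that enters is that its balls grow at most exponentially.

Several ingredients come from elsewhere. The relation between cyclic homology and loop spaces goes back to Goodwillie \cite{Go} and Burghelea, and the use of $(1+F)^{-1}$ is the usual proof of equivariant localization \cite{BGV}. The map (2.4) is a smoothing in the manner of Gromov \cite{Gr} and Besson-Courtois-Gallot \cite{BCG}. Our covering estimate uses Maurey's empirical method \cite{Pi}. The idea of exploiting that chains of high degree have short steps on average appears, to our knowledge, first in OpenAI's work on the Bass conjecture \cite{OA1}. That work concerns traces of idempotents at elements of infinite order, and we use none of its results.

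\section{Preliminaries}

\subsection{Entire and local cyclic homology}

We write an algebraic differential form over a complex algebra $A$ as a pair $(x,y)$ of elements of $\bigoplus_{m\geq0}A^{\otimes m+1}$. The tensor $a_0\otimes\ldots\otimes a_m$ stands for $a_0da_1\ldots da_m$ in the first entry and for $da_0\ldots da_m$ in the second. Let ${\mathsf t}$ be the signed cyclic permutation and ${\mathsf N}=1+{\mathsf t}+\ldots+{\mathsf t}^m$. Then
$$
(b+B)(x,y)\,=\,(bx+(1-{\mathsf t})y,\ {\mathsf N}x-b'y).
\eqno(2.1)
$$
For a Banach algebra the {\bf entire cyclic homology} $HE_*(A)$ is the homology of the complex of pairs of sequences $(x_m)$ in the projective tensor powers such that
$$
\|x\|_\rho\,=\,\sum_m\rho^{-m}(m!)^{-1/2}\,\|x_m\|\,<\,\infty\quad\text{for some }\rho\geq1.
\eqno(2.2)
$$
The {\bf local cyclic homology} $HC^{\loc}_*(A)$ is the direct limit of the groups $HE_*(A_K)$. Here $K$ runs over the compact subsets of the open unit ball, and $A_K$ is the completion of the subalgebra generated by $K$ in the largest submultiplicative norm which is at most one on $K$. We use the following results, see \cite{Pu2} and \cite{Me}.
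\begin{itemize}
\item[i)] $HE_*$ is invariant under smooth homotopies. The group $HE_*(\C^n)$ is even and has the classes of the minimal idempotents as a basis.
\item[ii)] (Limit theorem) Let $A_1\subset A_2\subset\ldots\subset A$ be Banach algebras with the approximation property and with contractive inclusions. Suppose that $\bigcup A_n$ is dense in $A$ and that $\|a\|_A=\lim\|a\|_{A_n}$ on this union. Then $HC^{\loc}_*(A)=\varinjlim HC^{\loc}_*(A_n)$.
\end{itemize}

Until Theorem 4.3 the group $G$ is finitely generated. We denote by $|g|$ a word length, by $d$ the left invariant word metric, and by $B(x,R)$ its closed balls. For $\lambda\geq1$ let $\ell^1_\lambda(G)$ be the completion of $\C G$ in the norm $\sum|a_g|\lambda^{|g|}$. We fix $\lambda_0\geq1$.

\begin{lemma}
$HC^{\loc}_*(\ell^1_{\lambda_0}(G))\,=\,\varinjlim_{\lambda\searrow\lambda_0}HE_*(\ell^1_\lambda(G))$.
\end{lemma}

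\begin{proof}
By ii) the left hand side is the limit of the groups $HC^{\loc}_*(\ell^1_\lambda(G))$, which map to $HE_*(\ell^1_\lambda(G))$. For $\lambda>\lambda'$ the ball $K$ of radius $\frac12$ in $\ell^1_\lambda(G)$ is compact in $\ell^1_{\lambda'}(G)$, and the inclusion factors through $\ell^1_{\lambda'}(G)_K$. So the two direct systems are interlaced.
\end{proof}

\subsection{Auxiliary algebras}

As in \cite{Pu4}, $\C\langle X\rangle$ denotes the vector space with basis $\langle x\rangle$, $x\in X$, and product $\mu\mu'=\epsilon(\mu)\mu'$, where $\epsilon$ is the sum of the coefficients. Each $\mu_0$ with $\epsilon(\mu_0)=1$ defines a section of $\epsilon$. The homomorphisms
$$
\mu\,\mapsto\,(1-s)\mu+s\,\epsilon(\mu)\mu_0,\qquad s\in[0,1],
\eqno(2.3)
$$
show that $\epsilon:\C\langle X\rangle\to\C$ is a smooth homotopy equivalence for finite nonempty $X$.

Fix $a>0$ such that $\sum_g e^{-a|g|}<\infty$. For $\mu\in\C\langle G\rangle$ with real coefficients and $\epsilon(\mu)=1$ put
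$$
E_\mu(y)=a\sum_x\mu(x)\,d(x,y),\qquad
\chi_\mu(y)=\frac{e^{-E_\mu(y)}}{\sum_{y'}e^{-E_\mu(y')}}.
\eqno(2.4)
$$
Then $\mu\mapsto\sqrt{\chi_\mu}$ is an equivariant map to the unit sphere of $\ell^2(G,\R)$.

\begin{lemma}
Let $X=E_{\mu'}-E_\mu$. Then
$$
\big|\sqrt{\chi_{\mu'}}-\sqrt{\chi_\mu}\big|^2\,\leq\,
\log\sum_y\chi_\mu(y)e^{-X(y)}+\sum_y\chi_\mu(y)X(y).
\eqno(2.5)
$$
If $|X|\leq r$, then $|\sqrt{\chi_{\mu'}}-\sqrt{\chi_\mu}|\leq r$ and $|\log\chi_{\mu'}-\log\chi_\mu|\leq2r$.
\end{lemma}

\begin{proof}
The scalar product of the two unit vectors is $p=\sum\chi_\mu e^{-X/2}/(\sum\chi_\mu e^{-X})^{1/2}$. Now (2.5) follows from $2-2p\leq-2\log p$ and Jensen's inequality. If $|X|\leq r$, its right hand side is at most $r^2/2$ by Hoeffding's lemma. The last assertion is immediate from (2.4).
\end{proof}

\subsection{Differential forms on simplices}

Tangent vectors of the standard simplex $\Delta^m$, with barycentric coordinates $t_0,\ldots,t_m$, are measured in the $\ell^1$-norm. For a $q$-form put
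$$
\|\omega\|\,=\,\frac1{q!}\,\sup\{|\omega_t(X_1,\ldots,X_q)|:\ t\in\Delta^m,\ \|X_i\|_1\leq1\}.
\eqno(2.6)
$$
This norm is submultiplicative. For a face ${\bf i}=(i_0<\ldots<i_k)$ let
$$
\omega_{\bf i}=k!\sum_j(-1)^jt_{i_j}\,dt_{i_0}\ldots\widehat{dt_{i_j}}\ldots dt_{i_k}.
$$
Let $I$ be the integration map from forms to simplicial cochains and let $Wf=\sum f({\bf i})\omega_{\bf i}$ be the Whitney map. Let $H_i$ be the Poincar\'e operator of the linear contraction to the $i$-th vertex. Dupont's operator
$$
H\,=\,\sum_{\bf i}(-1)^k\,\omega_{\bf i}\wedge H_{i_k}\ldots H_{i_0}
$$
and the chain maps $I,W$ commute with restriction to faces and with permutations of the vertices. They satisfy (\cite{Du}, \cite[Section 3]{Ge})
$$
IW=1,\qquad dH+Hd=1-WI,\qquad IH=0,\qquad HW=0.
\eqno(2.7)
$$

\begin{lemma}
In degree $q$ one has $\|Wf\|\leq\sup|f|$, $\ \sup|I\omega|\leq2^q\|\omega\|$, and $\|H\omega\|\leq2^{q+1}\|\omega\|$, independently of $m$.
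\end{lemma}

\begin{proof}
The numbers $\omega_{\bf i}(X_1,\ldots,X_k)/k!$ are the maximal minors of the matrix $(t,X_1,\ldots,X_k)$. The sum of their absolute values is at most $\prod\|X_j\|_1$. Hence $\|\sum\omega_{\bf i}\wedge\beta_{\bf i}\|\leq\max\|\beta_{\bf i}\|$, if the sum runs over the faces of a fixed dimension. The integral formula for $H_i$ gives $\|H_i\omega\|\leq2\|\omega\|$. This proves the first and the third estimate. The second holds because the edges have length 2.
\end{proof}

\section{Cyclic complexes of group algebras}

\subsection{Twisted simplices}

\begin{definition}
An $m$-{\bf simplex} $\sigma$ with {\bf twist} $v\in G$ is a sequence $(x_i)_{i\in\Z}$ in $G$ with $x_{i+m+1}=vx_i$. Its {\bf faces} are obtained by deleting residue classes of indices modulo $m+1$. Its {\bf diameter} is that of the set $\{x_i:i\in\Z\}$, and its {\bf length} is
$$
\ell(\sigma)\,=\,\sum_{i=0}^m\max(1,d(x_{i-1},x_i)).
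\eqno(3.1)
$$
\end{definition}

Length and diameter do not increase on passing to faces. The diameter is finite if and only if $v$ has finite order. The group $G$ acts on simplices by left translation, which conjugates the twist. The map
$$
\sigma\,\mapsto\,x_{-1}^{-1}x_0\otimes x_0^{-1}x_1\otimes\ldots\otimes x_{m-1}^{-1}x_m
\eqno(3.2)
$$
identifies the orbits with the standard basis of $(\C G)^{\otimes m+1}$. Faces correspond to the Hochschild face maps, and the shift of indices to the cyclic permutation. This is the description of the forms over $\C G$ as coinvariants of twisted forms over $\C\langle G\rangle$ given in \cite[Lemmas 3.1 and 3.2]{Pu4}.

Write $x_L$ for the part of a chain $x$ which is supported on simplices of length $L$. Let ${\mathcal E}$ be the complex of pairs of infinite chains, with differential (2.1), whose entries satisfy
$$
\|x_L\|_\rho\,=\,O(\lambda^{-L})\qquad\text{for some }\rho\geq1\text{ and some }\lambda>\lambda_0.
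\eqno(3.3)
$$
Here and below (2.2) is formed with the unweighted $\ell^1$-norm. The length differs from the sum of the word lengths in (3.2) by at most $m+1$. So ${\mathcal E}$ is the union of the entire complexes in Lemma 2.1, and
$$
HC^{\loc}_*(\ell^1_{\lambda_0}(G))\,=\,H_*({\mathcal E}).
\eqno(3.4)
$$
Let ${\mathcal E}_R$ be the subcomplex supported on simplices of diameter at most $R$, and let ${\mathcal E}_\infty=\bigcup_R{\mathcal E}_R$.

\subsection{Passage to differential forms}

Attach to each $m$-simplex $\sigma$ a copy $\Delta_\sigma$ of $\Delta^m$, with coordinates indexed by $\Z/(m+1)\Z$. A family of smooth forms on the $\Delta_\sigma$ is called {\bf compatible} if it is $G$-invariant and is respected by the inclusions of faces and by the shift of indices. An example is the closed form
$$
F_0\,=\,\sum_{0\leq i<j\leq m}dt_i\wedge dt_j.
\eqno(3.5)
$$
Let $(C_*,b)$ be Connes' complex of ${\mathsf t}$-coinvariants of $\C G$, with the quotient norms. The maps $I$ and $W$ relate its dual $(C^*,b^*)$ to compatible forms. Let $S:C_m\to C_{m-2}$ be the transpose of $S^*f=I(F_0\wedge Wf)$, and put
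$$
{\mathcal C}=C_*\oplus C_*,\qquad D(x,y)=(bx,\ (1+S)x-by).
\eqno(3.6)
$$
The second summand has the opposite parity. We define the completion $\widehat{\mathcal C}$ by (3.3), and the subcomplexes $\widehat{\mathcal C}_R$, $\widehat{\mathcal C}_\infty$ as before.

\begin{lemma}
The complexes ${\mathcal E}/{\mathcal E}_\infty$ and $\widehat{\mathcal C}/\widehat{\mathcal C}_\infty$ have the same homology. The differential $D$ is bounded from $\|\cdot\|_\rho$ to $\|\cdot\|_{2\rho}$.
\end{lemma}

\begin{proof}
Let ${\mathsf P}={\mathsf N}/(m+1)$ and $\Gamma=(1-{\mathsf t})^{-1}(1-{\mathsf P})$. The elements $(0,y)$ with ${\mathsf P}y=0$ and their boundaries span a subcomplex of (2.1), which is contracted by $(x,y)\mapsto(0,\Gamma x)$. It is the kernel of the projection
$$
(x,y)\,\mapsto\,({\mathsf P}x,\ {\mathsf P}(y+b'\Gamma x))
$$
onto pairs of invariant chains. Identify the first entry with $C_*$ by ${\mathsf P}$ and the second by ${\mathsf N}$. As $b'{\mathsf N}={\mathsf N}b$, the quotient differential has the form (3.6), with $S$ replaced by the chain map $S'={\mathsf N}^{-1}{\mathsf P}b'\Gamma b{\mathsf P}$. All these operators are combinations of faces and shifts whose norms grow polynomially in $m$. So they extend to the completions and preserve the subcomplexes of bounded diameter. It remains to show $S=S'$.

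Both operators are given by universal formulas. It suffices to compare them on a simplex with $m+1$ distinct formal vertices, for which Connes' complex of the faces is the simplicial chain complex of $\Delta^m$. For $m=2$ both give the rotation invariant $0$-chain with coefficient sum $\frac12$. For $m>2$ the chain $(S-S')[\Delta^m]$ is a cycle by induction, and rotation multiplies it by $(-1)^m$. It is therefore the boundary of an $(m-1)$-chain with the same property. Rotation permutes the $(m-1)$-faces transitively, so such a chain is a multiple of $b[\Delta^m]$. Its boundary vanishes.
\end{proof}

Let ${\mathcal C}^L\subset{\mathcal C}$ be the finite dimensional subcomplex spanned by the simplices of length at most $L$. Let ${\mathcal A}_L$ be the algebra of compatible forms on these simplices. Adjoin an odd variable $\vartheta$ and extend $d$ to a derivation $D$ of ${\mathcal A}_L[\vartheta]$ by
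$$
D\vartheta\,=\,1+F_0.
\eqno(3.7)
$$
We write the elements of the dual of ${\mathcal C}^L$ as $f+\vartheta f'$. Its differential is $b^*f+(1+S^*)f'-\vartheta\,b^*f'$.

\begin{lemma}
The operators
$$
\begin{array}{l}
\widehat W(f+\vartheta f')=Wf-H(F_0\wedge Wf')+\vartheta\,Wf',\\[1mm]
\widehat I(\omega+\vartheta\omega')=I\omega+I(F_0\wedge H\omega')+\vartheta\,I\omega'
\end{array}
\eqno(3.8)
$$
are chain maps between the dual of ${\mathcal C}^L$ and ${\mathcal A}_L[\vartheta]$, and $\widehat I\,\widehat W=1$.
\end{lemma}

\begin{proof}
Up to sign their commutators with the differentials are $(1-WI-dH-Hd)(F_0\wedge Wf')$ and $I(F_0\wedge(1-WI-dH-Hd)\omega')$. Everything follows from (2.7).
\end{proof}

\subsection{A connection of small curvature}

For a point $t\in\Delta_\sigma$ define the mean occupation measure on $G$ by
$$
\bar\mu\,=\,\frac1o\sum_{i=0}^{o(m+1)-1}t_i\,\langle x_i\rangle
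\eqno(3.9)
$$
if the twist has finite order $o$, and by $\bar\mu=0$ otherwise. Let ${\mathcal N}_R$ be the family of open subsets on which $\bar\mu(B(x,R))<\frac34$ for all $x\in G$.

\begin{prop}
For every $\varepsilon>0$ there are $R$ and $L_0$ with the following property. For $L\geq L_0$ there is a compatible one-form $\xi$, defined on ${\mathcal N}_R$ in the simplices of length at most $L$, such that $F=F_0+d\xi$ and $\xi$ satisfy
$$
\|\xi\|\leq e^{\varepsilon L},\qquad
\|F^j\|\,\leq\,e^{\varepsilon L}\,\frac{\varepsilon^j}{j!}\quad\text{for all }j\geq0.
\eqno(3.10)
$$
\end{prop}

\begin{proof}
The construction uses an integer $K$, which is large in terms of $\varepsilon$. The radius $R$ depends on $K$, and $L$ is large in terms of both. The letter $c$ denotes constants which are independent of $\varepsilon,K,L$, of the simplex and of its twist.

\medskip\noindent Step 1: Paths and connections.\\
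Let $\widetilde\Delta_\sigma$ be the set of nondecreasing real sequences $(\tau_i)_{i\in\Z}$ with $\tau_{i+m+1}=\tau_i+1$. Simultaneous translation makes it a principal $\R$-bundle over $\Delta_\sigma$, with $t_i=\tau_{i+1}-\tau_i$. A point of it defines the path $\gamma:\R\to G$ which equals $x_i$ on $[\tau_i,\tau_{i+1})$. One has $\gamma(s+1)=v\gamma(s)$. The form
$$
\theta_0=\tfrac12\sum_{i=0}^m t_i\,d(\tau_i+\tau_{i+1})
$$
is a compatible connection with $d\theta_0=-F_0$. We will construct a second connection $\theta$ over ${\mathcal N}_R$ and put $\xi=\theta_0-\theta$, so that $F=-d\theta$. It will be made from smooth functions of $\tau$ which depend only on the path $\gamma$ and are equivariant under $G$ and $\R$. Thus it will be compatible.

Insert geodesic segments and repeat vertices. This makes every simplex of length at most $L$ a face of an $(L-1)$-simplex with $d(x_{i-1},x_i)\leq1$ for all $i$. So we estimate only on simplices of the latter kind. On them we use the Euclidean metric in the coordinates $\tau_1,\ldots,\tau_L$. Let $n(s)$ be the number of $i\in\Z$ with $|s-\tau_i|\leq3K/L$. Then
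$$
\int_0^1n(s)\,ds\,=\,6K.
\eqno(3.11)
$$

\medskip\noindent Step 2: Averaging in time.\\
Fix a smooth function $\kappa_0\geq0$ with support in $[-1,1]$ and integral one, and let $\kappa(s)=\frac LK\kappa_0(\frac LKs)$. Put
$$
\mu_s=\sum_{i\in\Z}\Big(\int_{\tau_i}^{\tau_{i+1}}\kappa(s-r)\,dr\Big)\langle x_i\rangle,
\qquad u(s)=\sqrt{\chi_{\mu_s}}.
\eqno(3.12)
$$
Then $u$ is a unit vector in the real Hilbert space ${\mathfrak H}_v$ of functions $f:\R\to\ell^2(G,\R)$ with $f(s+1)=vf(s)$ and $\|f\|^2=\int_0^1|f|^2<\infty$. It depends smoothly on $\tau$. Since $|d(x_{i-1},y)-d(x_i,y)|\leq1$, Lemma 2.2 gives $|\partial u(s)/\partial\tau_i|\leq a\sum_{k\in\Z}\kappa(s-\tau_i-k)$. Hence
$$
\int_0^1\Big|\frac{\partial u}{\partial\tau_i}\Big|\,ds\leq a,\qquad
\Big\|\frac{\partial u}{\partial\tau_i}\Big\|^2\leq c\,\frac LK.
\eqno(3.13)
$$

Translation acts orthogonally on ${\mathfrak H}_v$ by $(e^{r\partial}f)(s)=f(s-r)$. Let $\partial=J|\partial|$ be the polar decomposition of its generator. Diagonalize the unitary operator $v$ on $\ell^2(G)$. Over the spectral value $e^{i\phi}$ the functions $e^{i\zeta s}$, $\zeta\in\phi+2\pi\Z$, form an orthonormal basis. Minkowski's inequality therefore gives, for every bounded Borel function $g$,
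$$
\|g(|\partial|)f\|^2\,\leq\,\Big(\int_0^1|f|\,ds\Big)^2\ \sup_\phi\sum_{\zeta\in\phi+2\pi\Z}g(|\zeta|)^2.
\eqno(3.14)
$$
We denote by $\Pi_\Lambda$ the spectral projection of $|\partial|$ for $[0,\Lambda]$.

\medskip\noindent Step 3: The lowest frequencies.\\
We claim that there are $R$ and $0<\delta<1$, depending only on $K$, such that
$$
\|\Pi_\delta u\|^2\leq0.9\qquad\text{over }{\mathcal N}_R.
\eqno(3.15)
$$
Call $s$ good if $n(s)\leq600K$. By (3.11) the good times have density at least $0.99$. For good $s$ the measure $\mu_s$ is supported in $B(\gamma(s),600K)$. So $\chi_{\mu_s}(y)\leq e^{1200aK}e^{-ad(\gamma(s),y)}$ by Lemma 2.2. We may thus choose $R$ such that $\langle u(s),u(s')\rangle\leq0.01$ whenever $s,s'$ are good and $d(\gamma(s),\gamma(s'))>R$.

Let $B$ be a ball of radius $R$ and $M=100|B|$. The sequence $v^k\gamma(s)$, $0\leq k<M$, visits each point at most $M/o+1$ times, where $o\leq\infty$ is the order of $v$. So in any interval of length $M$ the path spends a fraction at most $\bar\mu(B)+|B|/M\leq0.76$ of the time in $B$. Consequently
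$$
\Big\|\frac1M\int_0^Me^{r\partial}u\,dr\Big\|^2\,\leq\,0.02+0.01+0.76\,=\,0.79.
$$
As $|\frac1M\int_0^Me^{ir\zeta}dr|^2\geq0.9$ for $|\zeta|\leq1/M$, the claim holds with $\delta=1/M$.

\medskip\noindent Step 4: A covering estimate.\\
Fix the vertices $x_i$, and let the times vary subject to $0\leq\tau_1\leq\ldots\leq\tau_L\leq1$. Let $\sqrt K\leq Q\leq L$. We claim that the vectors $\Pi_{L/Q}\,u$ are covered by $e^{cL}$ balls of radius $cQ^{-1/8}$, with $c$ independent of $Q$.

Suppose first that $Q\leq K^4$. Round $\tau_1,\ldots,\tau_L$ independently to neighbouring points $\tau'_i$ of $\frac1L\Z$, with $\Ex\tau'_i=\tau_i$. Altogether there are at most $8^L$ possible outcomes. The new times need not be ordered, but (3.12) still defines elements $\mu'_s$ of augmentation one and a vector $u'\in{\mathfrak H}_v$. The function $X=E_{\mu'_s}-E_{\mu_s}$ equals
$$
X(y)=a\sum_i\big(d(x_{i-1},y)-d(x_i,y)\big)\int_{\tau_i}^{\tau'_i}\kappa(s-r)\,dr.
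$$
At most $n(s)$ terms are nonzero, and they are independent. Each is bounded by $c/K$. Its mean is bounded by $c/K^2$, because $|\kappa'|\leq cL^2/K^2$. Hence $|\Ex X(y)|\leq c\,n(s)/K^2$, and $\Ex e^{-X(y)}\leq e^{c\,n(s)/K^2}$ by Hoeffding's lemma. Now (2.5), Jensen's inequality and (3.11) give
$$
\Ex\|u'-u\|^2\,\leq\,c/K\,\leq\,cQ^{-1/4}.
$$
Some outcome satisfies this bound.

Suppose next that $Q>K^4$. Round all times down to the grid of mesh $1/(L\lceil Q\rceil)$. The resulting vector $u'$ satisfies $|u'(s)-u(s)|\leq\min(2,\,c\,n(s)/(KQ))$, so $\|u'-u\|^2\leq c/Q$. Divide $[0,1)$ into $L$ equal intervals and select each independently with probability $Q^{-3/4}$. Let $u''$ be $Q^{3/4}u'$ on the selected intervals and zero on the others. Then $\Ex u''=u'$, and (3.14) gives
$$
\Ex\|\Pi_{L/Q}(u''-u')\|^2\,\leq\,Q^{3/4}\cdot L\cdot\frac{2L}Q\cdot L^{-2}\,=\,2Q^{-1/4}.
$$
Call an index $i\in\{1,\ldots,L\}$ relevant if $\lfloor L\tau_i\rfloor/L$ lies within $2K/L$ of a selected interval, modulo one. The expected number of relevant indices is at most $6KLQ^{-3/4}\leq6LQ^{-1/2}$. By Markov's inequality some selection satisfies both bounds up to a factor 3. The vector $u''$ is determined by the selection, the integers $\lfloor L\tau_i\rfloor$, and the rounded times with relevant index. This leaves at most $2^L4^L\lceil Q\rceil^{18LQ^{-1/2}}\leq e^{cL}$ possibilities, and proves the claim.

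\medskip\noindent Step 5: Frequency bands.\\
Put $Q_0=\sqrt K$ and $Q_{k+1}=Q_k^{9/8}$. For each $k$ with $Q_k\leq L$ let $P_k$ be the spectral projection of $|\partial|$ for $(L/Q_{k+1},L/Q_k]$. For the last such $k$ we use $(\delta,L/Q_k]$ instead. This last value satisfies $Q_k>L^{8/9}$, so we may assume $1/\delta\leq\log Q_k$ for it. Let $P_{-1}$ be the projection for $(L/Q_0,\infty)$. There are $O(\log L)$ bands, and $\sum_{k\geq-1}P_k=1-\Pi_\delta$. Define
$$
z_k\,=\,|\partial|^{-1/2}P_k\,u.
$$
We regard its differential $dz_k$ as an operator $\R^L\to{\mathfrak H}_v$, and write $\|\cdot\|_{(p)}$ for the Schatten quasi-norms. From (3.13) and (3.14) we get
$$
\|dz_{-1}\|_{(2)}^2\leq cLK^{-1/2},\qquad
\|dz_k\|_{(2)}^2\leq cL\log Q_k\quad(k\geq0).
\eqno(3.16)
$$
The first bound is good enough, and we put $w_{-1}=z_{-1}$. The other $z_k$ have to be modified.

\medskip\noindent Step 6: Reducing the differential.\\
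Fix $k\geq0$ and write $Q=Q_k$, $z=z_k$,
$$
\eta=Q^{0.45}L^{-1/2},\qquad\eta'=Q^{0.475}L^{-1/2}.
$$
The square of the norm of $|\partial|^{-1/2}P_k$ is at most $Q^{9/8}\log Q/L$. A path with $\gamma(0)=e$ can be indexed so that $x_0=e$ and $0\leq\tau_1\leq\ldots\leq\tau_L\leq1$. There are at most $|B(e,1)|^L$ choices for its vertices, and they determine its twist $x_L$. As $\frac98-\frac14<0.9$ and $K$ is large, Step 4 provides a set ${\mathcal R}$ of at most $e^{cL}$ such paths with the following property. For every path $\gamma$ with $\gamma(0)=e$ some $\gamma'\in{\mathcal R}$ has the same twist and satisfies $\|z(\gamma)-z(\gamma')\|\leq\eta$. We fix ${\mathcal R}$.

Let $\Xi_v$ be the set of triples $p=(r,g,\gamma')\in\R\times G\times{\mathcal R}$ such that $g\gamma'$ has twist $v$, modulo $(r,g,\gamma')\sim(r+1,vg,\gamma')$. It carries the product of Lebesgue measure and counting measures. For a path $\gamma$ of twist $v$ put
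$$
z_p=e^{r\partial}g\,z(\gamma'),\qquad
\varrho_p=(\|z_p-z(\gamma)\|^2+\eta^2)^{1/2},\qquad
m_p=\chi_{\mu^0_r}(g).
$$
Here $\mu^0_r$ is formed from $\gamma$ as in (3.12), with $\kappa_0$ in place of $\kappa$. These functions are well defined on $\Xi_v$. By Lemma 2.2,
$$
\int_{\Xi_v}m_p\leq|{\mathcal R}|\leq e^{cL},\qquad
\int_{\{\varrho_p\leq3\eta\}}m_p\geq e^{-cL},\qquad
\Big|\frac{\partial\log m_p}{\partial\tau_i}\Big|\leq c.
\eqno(3.17)
$$
For the second estimate take $g=\gamma(0)$, let $\gamma'$ approximate $g^{-1}\gamma$, and let $0\leq r\leq1/L$. Then $\|z_p-z(\gamma)\|\leq2\eta$, because $\|\partial z(\gamma')\|\leq\sqrt L$. Moreover $m_p\geq e^{-cL}$, because $\mu^0_r$ is supported in $B(g,2L)$.

Let $N=c_1L/\log Q$ with a constant $c_1\geq1$. Denote now by $\Ex$ the mean for the probability measure on $\Xi_v$ whose density is proportional to $m_p\varrho_p^{-N}$. We define
$$
w_k(\gamma)\,=\,\Ex\,z_p\,\in\,P_k{\mathfrak H}_v.
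\eqno(3.18)
$$
This is smooth in $\tau$ and equivariant under $G$ and $\R$. For large $K$ one has $\eta'/3\eta\geq Q^{0.01}$. Split the integral at $\varrho_p=\eta'$ and use (3.17). If $c_1$ is large enough, this gives
$$
\Ex\varrho_p\,\leq\,\eta'+\eta'e^{2cL}(3\eta/\eta')^N\,\leq\,2\eta'.
$$
Thus $\|w_k-z\|\leq2\eta'$ and
$$
\big\||\partial|^{1/2}w_k-P_ku\big\|^2\,\leq\,4Q^{-0.05}.
\eqno(3.19)
$$

Differentiation of (3.18) yields
$$
dw_k=\Ex\Big[(z_p-w_k)\otimes\big(N\varrho_p^{-2}\langle z_p-z,dz\rangle+d\log m_p\big)\Big]
=A\circ dz+A'+A''.
$$
The three terms are as follows. The operator $A=N\,\Ex[\varrho_p^{-2}(z_p-z)\otimes(z_p-z)]$ is positive and has trace at most $N$. The operator $A'=\Ex[(z_p-w_k)\otimes d\log m_p]$ has trace norm at most $c\eta'\sqrt L\leq c\sqrt L$. The remainder $A''$ has range in $\R(z-w_k)$ and norm at most $2\eta'N\eta^{-1}\|dz\|\leq L^3$.

We use two facts about singular values $s_i$. H\"older's inequality holds for all Schatten quasi-norms \cite{Mc}. By Rotfel'd's theorem, $Y\mapsto\sum g(s_i(Y))$ is subadditive if $g\geq0$ is concave and $g(0)=0$ \cite[Chapter IV]{Bh}. Together with (3.16) they show that $Y_k=A\circ dz+A'$ satisfies
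$$
\sum_is_i(Y_k)^{2/3}\leq(N\|dz\|_{(2)})^{2/3}+L^{1/3}\|A'\|_{(1)}^{2/3}
\leq\frac{cL}{(\log Q_k)^{1/3}}+cL^{2/3}.
\eqno(3.20)
$$
For $Y_{-1}=dw_{-1}$ the same sum is at most $cLK^{-1/6}$. The numbers $\log Q_k$ grow geometrically. So for large $L$
$$
\sum_{k\geq-1}\sum_is_i(Y_k)^{2/3}\,\leq\,cL\,(\log K)^{-1/3}.
\eqno(3.21)
$$

\medskip\noindent Step 7: The connection.\\
The one-form
$$
\alpha\,=\,\sum_{k\geq-1}\langle Jw_k,dw_k\rangle
$$
is invariant under $G$ and $\R$. Its value on the generator of the translations is $V=\sum_k\||\partial|^{1/2}w_k\|^2$. By (3.15) and (3.19) we have $V\geq\frac1{16}$ over ${\mathcal N}_R$ if $K$ is large. So $\theta=\alpha/V$ is a connection there.

For fixed $K$ the forms $\alpha$ and $d\alpha$ are bounded by a power of $L$. The same holds for $dV$, which is up to sign the contraction of $d\alpha$ with the generator. This proves the first estimate in (3.10) for large $L$. It also shows that the skew matrix of $d\theta$ is the sum of $\frac2V\sum_kY_k^*JY_k$ and a matrix of rank $O(\log L)$ and of polynomially bounded norm.

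Put $T=\varepsilon^{-2}$. We apply Rotfel'd's theorem to $g(x)=\log(1+Tx)\leq3(Tx)^{1/3}$. Since $\sum s_i(Y^*JY)^{1/3}\leq\sum s_i(Y)^{2/3}$, we obtain from (3.21)
$$
\sum_i\log(1+Ts_i(d\theta))\,\leq\,cT^{1/3}L(\log K)^{-1/3}+O(\log^2L)\,\leq\,\varepsilon L,
\eqno(3.22)
$$
if first $K$ and then $L$ is large enough. The value of $(d\theta)^j/j!$ on an orthonormal $2j$-frame is the Pfaffian of a compression of $d\theta$. Its square is at most the product of the $2j$ largest singular values. So its absolute value is at most $T^{-j}e^{\varepsilon L/2}$.

It remains to pass to the norm (2.6). The $\ell^1$-unit ball in the tangent space of $\Delta_\sigma$ is the convex hull of the halves of the edge vectors. Up to sign, an edge vector lifts to the characteristic vector of an interval in $\{1,\ldots,L\}$. A matrix with such columns has all its minors in $\{0,\pm1\}$. By the Cauchy-Binet formula $2j$ of these vectors span a volume of at most $\binom L{2j}^{1/2}\leq\varepsilon^{-j}e^{\varepsilon L/2}$. Therefore
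$$
\|F^j\|\,\leq\,\frac{j!}{(2j)!}\,(\varepsilon T)^{-j}e^{\varepsilon L}
\,\leq\,e^{\varepsilon L}\,\frac{\varepsilon^j}{j!}.
$$
\end{proof}

\subsection{Contracting homotopies}

Let ${\mathcal C}^L_R\subset{\mathcal C}^L$ be spanned by the simplices of diameter at most $R$.

\begin{prop}
For $\rho\geq1$ and $\varepsilon>0$ there are $\rho',R_0$ and $C$ such that for all $R'\geq R_0$ and all $L$ the complex ${\mathcal C}^L/{\mathcal C}^L_{R'}$ has a contracting homotopy $h_L$ with
$$
\|h_Lx\|_{\rho'}\,\leq\,Ce^{\varepsilon L}\,\|x\|_\rho.
\eqno(3.23)
$$
\end{prop}

\begin{proof}
Apply Proposition 3.4 with a number $\varepsilon'\leq\varepsilon/2$, to be chosen in terms of $\rho$. For $L<L_0$ we use the restriction of the form constructed for $L_0$. Put $R_0=4R$. Let ${\mathcal A}^0\subset{\mathcal A}_L$ be the ideal of forms which vanish on the simplices of diameter at most $R'$. By Lemma 3.3 the dual of ${\mathcal C}^L/{\mathcal C}^L_{R'}$ is a retract of ${\mathcal A}^0[\vartheta]$. We contract the latter complex.

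\medskip\noindent Step 1: Concentrated paths.\\
Fix a smooth function $\varphi:[0,1]\to[0,1]$ which vanishes on $[0,0.6]$ and equals one on $[\frac34,1]$. Put
$$
\varphi_i=\varphi\big(\bar\mu(B(x_i,2R))\big),\qquad\nu=\sum_{i=0}^mt_i\varphi_i.
$$
The measure $\bar\mu$ is invariant under the twist, so $\varphi_i$ is periodic in $i$. If a ball of radius $R$ has mass at least $\frac34$, then $\varphi_i=1$ for the vertices in this ball. Hence $\{\nu<\frac34\}\subset{\mathcal N}_R$.

On ${\mathcal O}=\{\nu>\frac12\}$ define the homotopy
$$
\Phi:[0,1]\times{\mathcal O}\to\Delta_\sigma,\qquad
\Phi(s,t)_i=(1-s)t_i+s\,t_i\varphi_i/\nu.
\eqno(3.24)
$$
It preserves faces and is compatible. The mass of a ball is linear in $t$, with coefficients in $[0,1]$. So the derivatives of $\nu$ and $\Phi$ are bounded in the $\ell^1$-norms by an absolute constant. Two balls of mass greater than $\frac12$ intersect. Therefore $\Phi(1,\cdot)$ maps a neighbourhood of each point into a face of diameter at most $4R$, and it pulls ${\mathcal A}^0$ back to zero.

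The form $\xi'=\int_0^s\iota_{\partial/\partial s}\Phi^*F_0$ vanishes at $s=0$ and satisfies $d\xi'=\Phi^*F_0-F_0$. So $\Phi^*$ extends to a homomorphism of differential algebras with $\Phi^*\vartheta=\vartheta+\xi'$. By the homotopy formula the operator $k=-\int_0^1\iota_{\partial/\partial s}\Phi^*$ satisfies
$$
Dk\omega+kD\omega=\omega\quad\text{on }{\mathcal O},\qquad\omega\in{\mathcal A}^0[\vartheta].
$$

\medskip\noindent Step 2: Gluing.\\
On ${\mathcal N}_R$ the element $\Theta=(\vartheta+\xi)(1+F)^{-1}$ satisfies $D\Theta=1$. The inverse is a finite sum on each simplex. Let $\psi$ be a fixed smooth function of $\nu$ which vanishes for $\nu\leq0.6$ and equals one for $\nu\geq0.7$. Then $(1-\psi)\Theta$ is defined everywhere, and
$$
\beta\,=\,1-D((1-\psi)\Theta)\,=\,\psi+d\psi\wedge\Theta
$$
is even, closed, and supported in ${\mathcal O}$. Consequently
$$
h\omega\,=\,(1-\psi)\Theta\,\omega+\beta\,k\omega
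\eqno(3.25)
$$
is a contracting homotopy of ${\mathcal A}^0[\vartheta]$. Let $h_L$ be the transpose of $\widehat I\,h\,\widehat W$.

\medskip\noindent Step 3: Estimates.\\
For a form with components $\omega_q$ of degree $q$ put
$$
|\omega|_\rho=\sum_q\rho^q\sqrt{q!}\ \sup_\sigma\|\omega_q\|.
$$
Use the same formula with supremum norms for cochains, and add the norms of the two coefficients if $\vartheta$ occurs. Since $(p+q)!\leq2^{p+q}p!\,q!$, one has $|\omega\omega'|_\rho\leq|\omega|_{2\rho}|\omega'|_{2\rho}$.

The operators $\widehat I,\widehat W,k$ and the multiplications by $\psi$ and $d\psi$ change degrees by at most one. By Lemma 2.3 and Step 1 their norms in degree $q$ grow at most exponentially in $q$, with absolute constants. So for an absolute constant $C_0$ they are bounded from $|\cdot|_{C_0\rho}$ to $|\cdot|_\rho$, uniformly in $L$ and $R'$. The only other operation in (3.25) is one multiplication by $\Theta$ in each term. Given $\rho_1$, (3.10) implies on ${\mathcal N}_R$, for $L\geq L_0$,
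$$
|(1+F)^{-1}|_{2\rho_1}\,\leq\,e^{\varepsilon'L}\sum_j(4\rho_1^2\varepsilon')^j\,\frac{\sqrt{(2j)!}}{j!}
\,\leq\,2e^{\varepsilon'L},
$$
provided that $16\rho_1^2\varepsilon'\leq1$. Then $|\Theta|_{\rho_1}\leq Ce^{2\varepsilon'L}$ for all $L$. We take $\rho_1=2C_0^2\rho$ and choose $\varepsilon'$ accordingly. This gives $|\widehat Ih\widehat Wf|_\rho\leq Ce^{\varepsilon L}|f|_{\rho_2}$ for a fixed multiple $\rho_2$ of $\rho$.

The norm dual to $\|\cdot\|_\rho$ is at most $|\cdot|_\rho$ and at least $\frac14|\cdot|_{\rho/2}$. So (3.23) holds with $\rho'=2\rho_2$.
\end{proof}

\section{Local cyclic homology of group algebras}

\begin{theorem}
Let $G$ be a finitely generated group and let $\lambda_0\geq1$. The inclusion ${\mathcal E}_\infty\subset{\mathcal E}$ induces an isomorphism
$$
\varinjlim_R H_*({\mathcal E}_R)\,\overset{\simeq}{\longrightarrow}\,HC^{\loc}_*(\ell^1_{\lambda_0}(G)).
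\eqno(4.1)
$$
\end{theorem}

\begin{proof}
By (3.4) and Lemma 3.2 we have to show that $\widehat{\mathcal C}/\widehat{\mathcal C}_\infty$ is acyclic. Let $x\in\widehat{\mathcal C}$ satisfy $Dx\in\widehat{\mathcal C}_\infty$ and $\|x_L\|_\rho=O(\lambda^{-L})$, where $\lambda>\lambda_0$. Choose $\varepsilon>0$ with $\lambda'=\lambda e^{-2\varepsilon}>\lambda_0$. Apply Proposition 3.5 to $2\rho$, obtaining contractions $h_L$ and a number $\rho'\geq2\rho$. Apply it again to $\rho'$, obtaining $h'_L$ and $\rho''$. Fix $R'$ which is admissible for both and satisfies $Dx\in\widehat{\mathcal C}_{R'}$. We calculate modulo $\widehat{\mathcal C}_{R'}$.

The chain
$$
y_L\,=\,D\sum_{l\leq L}x_l\,=\,-D\sum_{l>L}x_l
$$
is a cycle in ${\mathcal C}^L/{\mathcal C}^L_{R'}$ by the first expression. It satisfies $\|y_L\|_{2\rho}=O(\lambda^{-L})$ by the second. Since $Dx_L=y_L-y_{L-1}$, the chain
$$
z_L\,=\,x_L-h_Ly_L+h_{L-1}y_{L-1}
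$$
is a cycle in the same complex, and $\|z_L\|_{\rho'}=O(e^{\varepsilon L}\lambda^{-L})$. Thus
$$
x\,=\,\sum_Lz_L\,=\,D\sum_Lh'_Lz_L.
$$
The chain $h'_Lz_L$ is supported in length at most $L$, and its norm $\|\cdot\|_{\rho''}$ is $O(\lambda'^{-L})$. So the last sum satisfies (3.3), and $x$ is a boundary.
\end{proof}

\subsection{The homogeneous and elliptic parts}

A simplex of diameter at most $R$ has a twist of finite order which is conjugate into $B(e,R)$. So ${\mathcal E}_R$ is a finite direct sum of subcomplexes ${\mathcal E}_{R,[v]}$, labeled by conjugacy classes of torsion elements. For $R\geq1$ its simplices satisfy $\ell(\sigma)\leq R(m+1)$. Hence (3.3) reduces on ${\mathcal E}_R$ to the entire growth condition (2.2).

\begin{theorem}
For every $v\in G$ of finite order there is an isomorphism
$$
\varinjlim_R H_*({\mathcal E}_{R,[v]})\,\simeq\,\bigoplus_{k\equiv*\ (2)}H_k(Z_v,\C),
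\eqno(4.2)
$$
which is natural for inclusions of groups.
\end{theorem}

\begin{proof}
Let $U$ be the group generated by $v$. For a finite nonempty $U$-invariant set $X\subset G$ let ${\mathcal E}(X)$ be the entire complex on the $U$-orbits of simplices with twist $v$ and vertices in $X$.

\medskip\noindent Step 1:\\
Choose representatives of $U\backslash X$ and write $x_i=u_i\bar x_i$ with $u_i\in U$. Send a simplex to the tensor with entries $u_{i-1}^{-1}u_i\otimes\langle\bar x_i\rangle$. As in \cite[Lemma 3.1]{Pu4}, this identifies ${\mathcal E}(X)$ with the summand of degree $v$ in the entire complex of the $U$-graded algebra $\C U\otimes\C\langle U\backslash X\rangle$. By (2.3) this algebra has the same entire cyclic homology as $\C U$, compatibly with the grading.

The summand of degree $v$ in $HE_*(\C U)$ is an eigenspace for the dual group of $U$, which permutes the minimal idempotents simply transitively. So it is a line, and the augmentation maps it onto $HE_*(\C)$. We conclude that the map
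$$
{\mathcal E}(X)\,\longrightarrow\,{\mathcal E}(\mathrm{pt})
\eqno(4.3)
$$
to the entire complex of $\C$, which forgets the vertices, is a quasi-isomorphism.

\medskip\noindent Step 2:\\
Let ${\mathcal P}_R$ be the poset of the sets $X$ of diameter at most $R$. The centralizer $Z_v$ acts on it with finite stabilizers. There are finitely many orbits, because for $x\in X$ the element $x^{-1}vx\in B(e,R)$ determines the coset $Z_vx$. Consider the double complex with columns
$$
\Big(\bigoplus_{X_0\subsetneq\ldots\subsetneq X_k\ \mathrm{in}\ {\mathcal P}_R}{\mathcal E}(X_0)\Big)_{Z_v},\qquad k\geq0.
\eqno(4.4)
$$
It has finitely many columns and maps to ${\mathcal E}_{R,[v]}$. Its rows split according to the vertex set $Y$ of a simplex. Before passage to coinvariants, the summand for $Y$ is a multiple of the chain complex of the poset $\{X\in{\mathcal P}_R:X\supset Y\}$. This poset has a least element. The stabilizers are finite and only finitely many orbits of sets $Y$ occur. So the rows of (4.4) resolve ${\mathcal E}_{R,[v]}$.

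On the other hand, (4.3) induces a quasi-isomorphism on each column, again because the stabilizers are finite. Its target is the double complex $C_*({\mathcal P}_R)_{Z_v}\otimes{\mathcal E}(\mathrm{pt})$. Hence
$$
H_*({\mathcal E}_{R,[v]})\,\simeq\,\bigoplus_{k\equiv*\ (2)}H_k\big(C_*({\mathcal P}_R)_{Z_v}\big).
$$
The union of the ${\mathcal P}_R$ is directed, hence contractible. Its chain complex is thus a projective resolution of the $\C Z_v$-module $\C$, and (4.2) follows in the limit. The maps (4.3) and the complexes (4.4) are natural for inclusions of groups, after enlarging $R$.
\end{proof}

\subsection{The general formula}

\begin{theorem}
For every discrete group $G$ there is an isomorphism
$$
HC^{\loc}_*(\ell^1(G))\,\simeq\,
\bigoplus_{[v],\ \mathrm{ord}(v)<\infty}\ \ \bigoplus_{k\equiv*\ (2)}H_k(Z_v,\C),
\eqno(4.5)
$$
which is natural for inclusions of groups. If $G$ is finitely generated, then $\ell^1_\lambda(G)\subset\ell^1(G)$ induces an isomorphism in local cyclic homology for every $\lambda\geq1$.
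\end{theorem}

\begin{proof}
For finitely generated groups (4.5) follows from Theorems 4.1 and 4.2. The second assertion holds because ${\mathcal E}_\infty$ does not depend on $\lambda_0$.

By Shapiro's lemma the right hand side of (4.5) is the homology of $G$ with coefficients in the permutation module on its torsion elements. So it commutes with directed unions of groups. The limit theorem now gives (4.5) for countable groups. Every compact subset of $\ell^1(G)$ is supported in a countable subgroup. Hence $HC^{\loc}_*(\ell^1(G))$ is the direct limit over these subgroups, and the general case follows.
\end{proof}

In particular, the local cyclic homology of $\ell^1(G)$ for a torsion-free group $G$ is the homology of $BG$ with complex coefficients, graded by parity.

\begin{remark}
The map $HC^{\loc}_*(\ell^1(G))\to HC^{\loc}_*(C^*_r(G))$ need not be injective. In \cite{OA2} a group $G\supset\Z^2$ is constructed such that $H_2(\Z^2,\C)$ injects into $H_2(G,\C)$, while the Bott class of $\Z^2$ vanishes in $K_0(C^*_r(G))$. By the naturality of $\mathrm{(4.5)}$ the Chern character of this class is nonzero over $\ell^1(G)$. It vanishes over $C^*_r(G)$.
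\end{remark}

\end{document}
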